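\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ga}{\mathbb{G}_{\operatorname{a}}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\LG}{\operatorname{LG}}
\newcommand{\OG}{\operatorname{OG}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}

\renewcommand\labelenumi{(\roman{enumi})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{sit}[theorem]{}

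\title[Non-ruled linear sections]{Non-ruled Fano linear sections in the three Mukai series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a spinor variety, a Grassmannian or a Lagrangian Grassmannian of large rank. We show that beyond an explicit codimension a very general linear section of $M$ is not stably birational to a variety of smaller dimension. Thus no birational model of it contains a cylinder. The bound is optimal for all Lagrangian Grassmannians of large rank, and for infinitely many members of the other two series. In particular, the high-dimensional analogues of the Mukai fourfolds of genus $9$ are not even ruled.
\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\CC$ unless another one is specified. A \emph{cylinder} in a projective variety is a nonempty affine open subset of the form $Z\times\Aff^1$, and a variety having one is \emph{cylindrical}. For a smooth Fano variety of Picard rank $1$, cylindricity is equivalent to the existence of an effective $\Ga$-action on the affine cone (\cite[Cor.~3.2]{KPZ}). A cylindrical variety is \emph{ruled}, that is, birational to a product $Z\times\PP^1$.

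The Mukai varieties of genus $7$, $8$ and $9$ are the linear sections of the spinor variety $\OG^+(5,10)$, the Grassmannian $\Gr(2,6)$ and the Lagrangian Grassmannian $\LG(3,6)$. Prokhorov and Zaidenberg \cite{PZ1,PZ2} found cylindrical fourfolds in each of these families. In \cite[\S6]{PZ2} they asked how far cylindricity and rationality extend, and pointed to the lack of tools for excluding cylinders. Later work on these three families produced more cylinders: in general fourfolds \cite{HT}, in dimension at least $5$ \cite[Prop.~A.1]{KP}, and in threefolds of genus $9$ \cite{Vi}.

Each of the three homogeneous spaces belongs to an infinite series, and we study the same questions along these series. We find an explicit codimension beyond which a very general linear section is not ruled. In many cases it is exactly the codimension where the elementary proof of rationality stops.

Let us mention the related results. Koll\'ar \cite{Ko} proved non-ruledness of very general Fano hypersurfaces of large degree by degeneration; see \cite{Fi} for a recent improvement. Degenerations to quadric bundles were used by Schreieder \cite{Sch} to prove stable irrationality of hypersurfaces of logarithmic degree. This has now been extended to bounded degree in \cite{Ho,BBPZ}. For hypersurfaces in Grassmannians, Yoshino \cite{Yo} and Lange--Zhang \cite{LZ} proved stable irrationality when the degree grows logarithmically with the dimension. On the positive side, Bolognesi, Ciliberto and Verra \cite{BCV} showed that a general linear section of $\Gr(2,n)$ of index $1$ is rational for odd $n\ge5$.

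\subsection{Notation}
We write $i\oplus j$ for the sum of nonnegative integers in base $2$ without carries. The \emph{Hopf--Stiefel number} is (cf.\ \cite{Yu})
\[
k\circ l=\#\{i\oplus j\mid 0\le i<k,\ 0\le j<l\}.
\]
Throughout, $M$ is one of the following varieties in its minimal embedding, and $N=\dim M$. The table defines two integers $\kappa_0(M)\le\kappa(M)$.
\[
\begin{array}{c|c|c|c|c}
 & M & \text{index} & \kappa_0(M) & \kappa(M)\\ \hline
\text{(S)} & \OG^+(k,2k) & 2k-2 & k-1 & 2^{\lceil\log_2k\rceil}-1\\
\text{(G)} & \Gr(k,k+l),\ k\le l & k+l & l & k\circ l\\
\text{(L)} & \LG(k,2k) & k+1 & 1 & 1
\end{array}
\]
A linear section of $M$ is \emph{very general} if it can be given by equations whose coefficients are algebraically independent over $\QQ$. We call a variety \emph{stably minimal} if it is not stably birational to a variety of smaller dimension. A stably minimal variety of positive dimension is neither ruled nor stably rational.

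\subsection{On the content.}
The results are stated in Section \ref{sec:main}. In Section \ref{sec:prelim} we reduce the problem to finding a single linear section which has an anisotropic quadratic singularity at the generic point of a non-uniruled subvariety. The difficulty is that the second derivatives of a linear form on $M$ are heavily constrained. In Section \ref{sec:constr} we construct such a section of codimension $2$ in case (L). In Section \ref{sec:proof} we combine that construction with a dyadic coloring of the entries of a skew matrix to treat cases (S) and (G), and finish the proof. Section \ref{sec:rem} lists what remains open.

\section{Main results}\label{sec:main}

\begin{theorem}\label{thm:main}
There is a constant $N_0$ with the following property. Let $M$ be of type {\rm(S)}, {\rm(G)} or {\rm(L)} with $\dim M\ge N_0$, and assume in case {\rm(G)} that $k\ge(\log_2l)^4$. If
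\[
\kappa(M)<c<\dim M,
\]
then a very general linear section $X\subset M$ of codimension $c$ is stably minimal.
\end{theorem}

The proof occupies Sections \ref{sec:prelim}--\ref{sec:proof}. If $c$ is less than the index of $M$, then $X$ is a smooth Fano variety of Picard rank $1$. Thus \cite[Cor.~3.2]{KPZ} yields the following.

\begin{corollary}
No variety birational to $X$ as in Theorem \textup{\ref{thm:main}} contains a cylinder. If $X$ is Fano, then the affine cone over $X$ has no effective $\Ga$-action.
\end{corollary}

The next lemma records the elementary constructions in the opposite direction. The charts used in its proof are recalled in \ref{sit:charts}.

\begin{lemma}\label{lem:rational}
Let $k\ge3$. A general linear section $X\subset M$ of codimension $c\le\kappa_0(M)$ is rational. It is cylindrical if $c<\kappa_0(M)$ or $M$ is of type {\rm(L)}.
\end{lemma}

\begin{proof}
In the matrix chart, the equations of $X$ are affine-linear in a set of $\kappa_0(M)$ entries: the first row in cases (S) and (G), and the first diagonal entry in case (L). General equations have rank $c$ in these entries. So $X$ contains $U\times\Aff^{\kappa_0(M)-c}$, where $U$ is open in the space of the other entries.

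Let $c=1$ in case (L), and regard the entries outside the first $2\times2$ diagonal block as parameters. The equation is a multiple of the determinant of this block plus an affine-linear function of it. Over an open set of parameters, a translation brings it to the form $uv-w^2=\delta$. The subset $u\ne0$ is a cylinder with fiber coordinate $w$.
\end{proof}

When $\kappa_0(M)=\kappa(M)$, Theorem \ref{thm:main} and Lemma \ref{lem:rational} give a complete answer.

\begin{theorem}\label{thm:sharp}
Let $M$ be as in Theorem \textup{\ref{thm:main}}, and let $X\subset M$ be a very general linear section of codimension $c$, where $0<c<\dim M$. In each of the following cases, ruledness, rationality and stable rationality of $X$ are all equivalent to the stated condition on $c$:
\begin{enumerate}
\item $M=\OG^+(k,2k)$ with $k$ a power of $2$: $c\le k-1$;
\item $M=\Gr(k,k+l)$ with $l$ divisible by $2^{\lceil\log_2k\rceil}$: $c\le l$;
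\item $M=\LG(k,2k)$: $c=1$.
\end{enumerate}
In case {\rm(iii)} they are also equivalent to cylindricity of $X$.
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

We use two known theorems. Recall that the \emph{first Witt index} $i_1(\psi)$ of an anisotropic quadratic form $\psi$ is the least positive Witt index that $\psi$ acquires over a field extension.

\begin{theorem}[Karpenko--Merkurjev \cite{KM}]\label{thm:KM}
Let $Q=\{\psi=0\}$ be an anisotropic projective quadric over a field $K$ of characteristic $0$. Let $Y$ be a complete $K$-variety all of whose closed points have even degree. If $Y$ has a point over $K(Q)$, then $\dim Y\ge\dim Q-i_1(\psi)+1$.
\end{theorem}

Let $\KK$ be the field of Puiseux series in $\epsilon$ over $\CC$. We write $\mathrm{SB}$ for the set of stable birational classes of varieties over a given field.

\begin{theorem}[{Nicaise--Shinder \cite{NS}; see \cite[\S2.2]{NO}}]\label{thm:vol}
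There is a homomorphism $\operatorname{Vol}\colon\ZZ[\mathrm{SB}_\KK]\to\ZZ[\mathrm{SB}_\CC]$ with the following property. For every strictly semistable proper model of a smooth $\KK$-variety $X$,
\[
\operatorname{Vol}[X]=\sum_D(-1)^{\dim X-\dim D}[D],
\]
where $D$ runs over the strata of the special fiber.
\end{theorem}

It is known that quadrics with $i_1=1$ are not ruled, see \cite{To}. The next lemma applies the same idea over a base.

\begin{lemma}\label{lem:bundle}
Let $\Sigma$ be a non-uniruled variety and $K=\CC(\Sigma)$. Then $\Sigma$ is stably minimal. So is any variety $E$ with $\CC(E)=K(Q)$, where $Q$ is an anisotropic quadric over $K$ of positive dimension with first Witt index $1$.
\end{lemma}

\begin{proof}
Any dominant rational map $E'\times\PP^b\dashrightarrow\Sigma$ factors through $E'$. This gives the first assertion. It also shows that, if $E'$ is stably birational to $E$, then $K\subset\CC(E')$, and a smooth projective model $Y$ of $\CC(E')/K$ is stably birational to $Q$ over $K$.

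By the Lang--Nishimura lemma, $Y$ and $Q$ have points over the same extensions of $K$. Hence $Y$ has a point over $K(Q)$ and, by Springer's theorem, no closed point of odd degree. Theorem \ref{thm:KM} gives $\dim Y\ge\dim Q$, that is, $\dim E'\ge\dim E$.
\end{proof}

\begin{sit}\label{sit:hess}
Let $\Sigma\subset M$ be an irreducible subvariety, $(\cO,\fm)$ the local ring of $M$ at its generic point, and $K=\cO/\fm$. Dividing by a fixed linear form not vanishing on $\Sigma$, we view linear forms as elements of $\cO$.

A system of linear forms $(f_0;f_1,\dots,f_{c-1})$ is \emph{singular along $\Sigma$} if $f_1,\dots,f_{c-1}$ can be completed by some $y_1,\dots,y_n$ to a regular system of parameters of $\cO$, and
\begin{equation}\label{eq:f0}
f_0=\sum_{i\ge1}r_if_i+\tilde q(y_1,\dots,y_n),
\end{equation}
where $r_i\in\cO$ and $\tilde q$ is a quadratic form over $\cO$. The reduction $q$ of $\tilde q$ modulo $\fm$ is the \emph{transversal form} of the system.
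\end{sit}

\begin{proposition}\label{prop:criterion}
In the setting of \textup{\ref{sit:hess}}, assume that $\Sigma$ is not uniruled and $n\ge2$. Assume also that there is a linear form $g$ such that $q\perp\langle-g\rangle$ is anisotropic over $K$ with first Witt index $1$. Then a very general linear section of $M$ of codimension $c$ is stably minimal.
\end{proposition}

\begin{proof}
Choose linear forms $g_0,\dots,g_{c-1}$ whose coefficients are algebraically independent over the field generated by those of $g$ and the $f_i$. Consider the family in $M\times\Aff^1_\epsilon$ given by
\begin{equation}\label{eq:family}
f_0-\epsilon^2g+\epsilon^3g_0=0,\qquad f_i+\epsilon^3g_i=0\quad(1\le i<c).
\end{equation}
The coefficients of these equations, as elements of $\KK$, are algebraically independent over $\QQ$. So there is a field isomorphism $\KK\cong\CC$ taking the fiber $X_\KK$ to any given very general section. In particular $X_\KK$ is smooth and irreducible, and it suffices to show that it is stably minimal.

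Blow up the closure of $\Sigma\times\{0\}$. Over its generic point take the chart $f_i=\epsilon f_i'$, $y_j=\epsilon y_j'$. By \eqref{eq:f0}, for $\epsilon\ne0$ the equations \eqref{eq:family} are equivalent to
\[
f_i'+\epsilon^2g_i=0,\qquad \tilde q(y')-g+\epsilon\Bigl(g_0-\sum r_ig_i\Bigr)=0 .
\]
At $\epsilon=0$ these define the smooth affine quadric $q(y')=g$ over $K$. Thus the special fiber of the closure of the generic fiber has a component $E$ as in Lemma \ref{lem:bundle}, and the family is smooth at the generic point of $E$.

After a base change, this model is dominated by a strictly semistable one, whose special fiber has a component birational to $E$. Since $E$ is stably minimal, only strata of maximal dimension can be stably birational to it. Hence $[E]$ has a positive coefficient in $\operatorname{Vol}[X_\KK]$. If $X_\KK$ were stably birational to a variety of smaller dimension, a semistable model of the latter would express $\operatorname{Vol}[X_\KK]$ through varieties of dimension less than $\dim E$. This is a contradiction.
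\end{proof}

\begin{sit}\label{sit:val}
Let $t_1,\dots,t_d$ be local coordinates at a smooth point of $\Sigma$. Order the monomials in them by degree, and then lexicographically. The exponent of the least monomial of a power series defines a valuation $\nu\colon K^*\to\ZZ^d$. The \emph{order} of $a\in K^*$ is the sum of the coordinates of $\nu(a)$. The \emph{class} $[a]\in\FF_2^d$ is $\nu(a)$ modulo $2$. Every class contains a squarefree monomial and, for each $e\ge d$, a monomial of degree $e$ or $e+1$.

A quadratic form over $K$ is \emph{separated} if it has a diagonalization $\langle a_1,\dots,a_n\rangle$ with nonzero coefficients of pairwise distinct classes.
\end{sit}

\begin{lemma}\label{lem:separated}
Let $q$ be a separated form in $n$ variables, where $n^3<2^d$. Then there is a squarefree monomial $g$ such that, for every nonzero subform $q'$ of $q$, the form $q'\perp\langle-g\rangle$ is anisotropic with first Witt index $1$.
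\end{lemma}

\begin{proof}
The nonzero terms of a sum $\sum a_ix_i^2$ have distinct valuations. So $q$ is anisotropic, and each of its nonzero values has one of the classes $[a_i]$. Choose $[g]$ different from all sums $[a_i]+[a_j]+[a_h]$. Then $q\perp\langle-g\rangle$ is separated, hence anisotropic.

Let $a\ne0$ be a value of $q'$, and put $K'=K(\sqrt{ga})$. The valuation extends to $K'$ with value group $\Gamma=\ZZ^d+\frac12\nu(ga)\ZZ$. The $\nu(a_i)$ stay distinct modulo $2\Gamma$, so $q'$ stays anisotropic. Since $q'$ represents $g$ over $K'$, the Witt index of $q'\perp\langle-g\rangle$ over $K'$ is $1$.
\end{proof}

\section{Construction of a singular linear section}\label{sec:constr}

\begin{sit}\label{sit:charts}
We work in the standard affine chart of $M$. In case (L) it consists of the symmetric matrices $(x_{ij})_{0\le i,j<k}$, and the linear forms on $M$ are the linear combinations of minors of all sizes, including the empty minor $1$. Put $r=k$ and $z_i=x_{ii}$.

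In the other two cases we use skew matrices $(x_{uv})_{u,v\ge0}$ whose entries vanish unless $\{u,v\}$ is an edge of the following graph:
\begin{itemize}
\item in case (S), the complete graph on $\{0,\dots,k-1\}$;
\item in case (G), the graph with edges $\{2i,2j+1\}$, where $0\le i<k$ and $0\le j<l$.
\end{itemize}
The linear forms are the linear combinations of the principal Pfaffians $\Pf(T)$, where $T$ is a set of indices. In case (G) the nonzero ones are, up to sign, the minors of a $k\times l$ matrix. For an edge $e=\{u<v\}$ we write $x_e=x_{uv}$. Put $r=\lfloor k/2\rfloor$ in case (S), $r=k$ in case (G), and $z_i=x_{2i,2i+1}$.

In all cases we call $z_0,\dots,z_{r-1}$ the \emph{diagonal} coordinates, and denote by $\mathfrak x$ the ideal generated by the other coordinates. A polynomial $F(z)$ is \emph{multi-affine} if it has degree at most $1$ in each $z_i$. It then defines a linear form $\widehat F$ on $M$: replace each monomial $\prod_{i\in I}z_i$ by the principal minor on $I$ in case (L), and by the Pfaffian on $\{2i,2i+1\mid i\in I\}$ otherwise. Expanding the determinants or Pfaffians gives
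\begin{equation}\label{eq:hat}
\widehat F\equiv F+\sum_{i<j}(\partial_i\partial_jF)\,\pi_{ij}\pmod{\mathfrak x^3}.
\end{equation}
Here $\partial_i=\partial/\partial z_i$, $\pi_{ij}=-x_{ij}^2$ in case (L), and otherwise
\[
\pi_{ij}=-x_{2i,2j}\,x_{2i+1,2j+1}+x_{2i,2j+1}\,x_{2i+1,2j}.
\]
\end{sit}

\begin{sit}\label{sit:param}
Let $p\ge4$ and $s$ be the least integers with $2^{p^2}>N^4$ and $2^s\ge2N$. Put
\[
d=p^2,\qquad L=10sd,\qquad m=\lfloor r/(d+1)\rfloor .
\]
Thus $d$ and $s$ are $O(\log N)$. The hypotheses of Theorem \ref{thm:main} bound $m$ from below by a positive constant times $(\log N)^3$. Every polynomial to which we apply Lemma \ref{lem:interp} below has degree $O(pL)=O((\log N)^{5/2})$, with absolute constants. We take $N_0$ so large that these degrees are at most $m-4$.

Split $\{0,\dots,r-1\}$ into blocks $I_0,\dots,I_d$ of size at least $m$. In each block $I_a$ mark two indices $a'$ and $a''$, and call the others \emph{ordinary}. Put $t_a=z_{a'}$, so that $\CC[t]=\CC[t_0,\dots,t_d]$ is a subring of $\CC[z]$. Let $J\subset\CC[z]$ be the ideal generated by the differences $z_i-t_a$ with $i\in I_a$. The ideal $\cI=(J,\mathfrak x)$ defines a linear subspace $\Lambda\cong\Aff^{d+1}$ of the chart, with coordinates $t_0,\dots,t_d$.
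\end{sit}

\begin{lemma}\label{lem:interp}
Let $G\in\CC[z]$ have degree at most $m-4$.
\begin{enumerate}
\item There is a multi-affine $F$ with $\deg F\le\deg G$ and $F\equiv G\pmod{J^2}$.
\item If $\partial_i^2G\in J$ for all $i$, one can achieve $F\equiv G\pmod{J^3}$.
\item In cases {\rm(S)} and {\rm(G)}, let $T$ be a set of $2j\le4$ indices containing no pair $\{2i,2i+1\}$. Then $G\cdot\Pf(T)$ is congruent modulo $\cI^{j+1}$ to a linear form on $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
A monomial of degree at most $m-4$ is congruent modulo $J$ to a squarefree monomial of the same degree which avoids any four prescribed variables. Apply this first to $G$ modulo $J$, and then to the coefficients of the differences $z_i-t_a$ in the remainder modulo $J^2$. This proves (i).

For (ii) we may subtract the polynomial found in (i) and assume $G\in J^2$. Write $G\equiv\sum_\sigma t^\sigma Q_\sigma\pmod{J^3}$, where the $Q_\sigma$ are quadratic forms in the differences, with constant coefficients. By the hypothesis, no $Q_\sigma$ contains a square $z_i^2$. It suffices to show that such a form is a combination of products $(z_i-z_{i_1})(z_j-z_{j_1})$ with four distinct indices and with both factors in $J$.

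This is clear for the part involving two different blocks. The part belonging to one block is $\sum_{i<j}c_{ij}z_iz_j$, where $c_{ij}=c_{ji}$ and $\sum_{j\ne i}c_{ij}=0$ for all $i$. As long as at least four variables remain, this relation allows us to eliminate one of them by subtracting products of the required shape. With three variables, the relations force the form to vanish.

For (iii), by the first observation we may assume that $G=\prod_{i\in I}z_i$, where the pairs $\{2i,2i+1\}$, $i\in I$, do not meet $T$. Take the Pfaffian on the union of $T$ and these pairs. The matchings containing all the pairs contribute $G\cdot\Pf(T)$. Every other matching has at least $j+1$ non-diagonal edges.
\end{proof}

\begin{construction}\label{con:sigma}
Arrange $t_1,\dots,t_d$ in a $p\times p$ grid. Let $A_1,\dots,A_p$ be the products along the rows, and $B_1,\dots,B_p$ the products along the columns. Put
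\[
b=t_0+\sum_iA_i+\Phi,\qquad \lambda=t_0^{2L+1}+\sum_jB_j^{2L+1},
\]
where $\Phi\in\CC[t]$ is a general form of degree $d+2$. Let
\[
\Sigma=\{b=0\}\subset\Lambda,\qquad K=\CC(\Sigma).
\]
The hypersurface $\Sigma$ is smooth at the origin, and by Bertini's theorem its closure in $\PP^{d+1}$ is smooth elsewhere. This closure has trivial canonical class, so $\Sigma$ is not uniruled. The functions $t_1,\dots,t_d$ are local coordinates on $\Sigma$ at the origin, and we use the valuation of \ref{sit:val}. From now on ``monomial'' means a monomial in $t_1,\dots,t_d$. Note that $t_0$ has order $p$.
\end{construction}

Put $b_a=\partial b/\partial t_a$ and $\lambda_a=\partial\lambda/\partial t_a$. Each $\lambda_a$ has order at least $2pL$.

\begin{lemma}\label{lem:grid}
The classes $[b_a\lambda_{\tilde a}]$, where $0\le a,\tilde a\le d$, are pairwise distinct.
\end{lemma}

\begin{proof}
View classes as subsets of the grid. We have $[b_0]=[\lambda_0]=0$. For $a\ne0$, the class $[b_a]$ is the row of $a$ with the cell $a$ removed, and $[\lambda_a]$ is the column of $a$ with the cell $a$ removed.

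If $a\ne0$, then $[b_a\lambda_{\tilde a}]$ has at least $p-2\ge2$ cells in the row of $a$. It has at most one cell in any other row, and in every row if $a=0$. So the class determines the row of $a$, or that $a=0$, and likewise the column of $\tilde a$. If two pairs $(a,\tilde a)$ and $(a_1,\tilde a_1)$ give the same class, then $[b_ab_{a_1}]=[\lambda_{\tilde a}\lambda_{\tilde a_1}]$. The left side is empty or consists of two cells in a row, and the right side is empty or consists of two cells in a column. Hence both are empty, and the pairs coincide.
\end{proof}

\begin{construction}\label{con:weights}
Choose monomials $w_a$ for each block and $u_i,v_i$ for each ordinary index, all of degree $d$ or $d+1$. Fix a block $I_a$, write $\sum'$ for a sum over its ordinary indices, and put $U=\sum'u_i$. Define polynomials $\alpha_i,\beta_i$ for $i\in I_a$ by
\[
\begin{aligned}
\alpha_i&=u_i, & \beta_i&=(1-U)v_i\quad(i\text{ ordinary}),\\
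\alpha_{a'}&=(1-U)(1-w_a),\quad & \beta_{a'}&=w_a\bigl(1-{\textstyle\sum'}\beta_i\bigr)+{\textstyle\sum'}u_iv_i,\\
\alpha_{a''}&=(1-U)w_a, & \beta_{a''}&=1-\beta_{a'}-{\textstyle\sum'}\beta_i .
\end{aligned}
\]
Direct substitution gives
\begin{equation}\label{eq:ab}
\sum_{i\in I_a}\alpha_i=\sum_{i\in I_a}\beta_i=1,\qquad
\alpha_{a'}\beta_{a'}=\sum_{i\in I_a\setminus\{a'\}}\alpha_i\beta_i .
\end{equation}
The least monomials of $(\alpha_i,\beta_i)$ are $(u_i,v_i)$ for ordinary $i$, $(1,w_a)$ for $i=a'$, and $(w_a,1)$ for $i=a''$. Put
\[
\ell_i=\alpha_ib_a,\quad\mu_i=\beta_i\lambda_a\quad(i\in I_a),\qquad
C=\sum_a\sum_{i\in I_a}\ell_i\mu_i\,(z_i-t_a)^2 .
\]
For $i\ne j$ define $h_{ij}=h_{ji}\in\CC[t]$ by
\[
h_{ij}=\ell_i\mu_j+\ell_j\mu_i-(\partial_i\partial_jC)|_\Lambda .
\]
The last term contributes $2\ell_j\mu_j$ to $h_{a'j}$ for $j\in I_a$, and nothing to the other $h_{ij}$.
\end{construction}

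\begin{lemma}\label{lem:identity}
There are multi-affine polynomials $P,R,F$ such that
\begin{equation}\label{eq:identity}
\widehat P\equiv b\pmod{\cI},\qquad
\widehat F-\widehat P\widehat R\equiv-C+\sum_{i<j}h_{ij}\pi_{ij}\pmod{\cI^3}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:interp}(i) there are multi-affine $P$ and $R$ with
\[
P\equiv b+\sum_a\sum_{i\in I_a}\ell_i(z_i-t_a),\qquad
R\equiv\lambda+\sum_a\sum_{i\in I_a}\mu_i(z_i-t_a)\pmod{J^2}.
\]
On $\Lambda$ we have $\partial_iP=\ell_i$, $\partial_iR=\mu_i$ and $\partial_i^2C=2\ell_i\mu_i$ for all $i$. For $i=a'$ these three equalities follow from \eqref{eq:ab}. Since $\partial_i^2(PR)=2\,\partial_iP\,\partial_iR$, we get $\partial_i^2(PR-C)\in J$. So Lemma \ref{lem:interp}(ii) gives a multi-affine $F\equiv PR-C\pmod{J^3}$. Then
\[
\partial_i\partial_jF-P\,\partial_i\partial_jR-R\,\partial_i\partial_jP\equiv h_{ij}\pmod J,
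\]
and \eqref{eq:identity} follows from \eqref{eq:hat}.
\end{proof}

\begin{lemma}\label{lem:classes}
The monomials $u_i,v_i,w_a$ can be chosen so that the elements
\begin{equation}\label{eq:list}
\ell_i\mu_i\quad(i\notin\{0',\dots,d'\})\qquad\text{and}\qquad h_{ij}\quad(i<j)
\end{equation}
of $K$ are nonzero and have pairwise distinct classes. Their orders are at least $2pL$.
\end{lemma}

\begin{proof}
Choose the classes of these monomials independently and uniformly in $\FF_2^d$. For $i\in I_a$ and $j\in I_{\tilde a}$, the class
\[
[\ell_i\mu_j]=[b_a\lambda_{\tilde a}]+[\alpha_i]+[\beta_j]
\]
is a constant plus a sum of some of the random variables. By Lemma \ref{lem:grid}, the constant determines $(a,\tilde a)$. The list of least monomials in \ref{con:weights} then shows that distinct ordered pairs $(i,j)$ give distinct expressions, with two exceptions in each block: $(a',a')$ agrees with $(a'',a'')$, and $(a',a'')$ agrees with $(a'',a')$. Two distinct expressions take the same value with probability at most $2^{-d}$. As $r^4<2^d$, there is a choice with no further coincidences.

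For this choice $\nu(\ell_i\mu_j)\ne\nu(\ell_j\mu_i)$ whenever $i\ne j$. Indeed, the classes differ unless $\{i,j\}=\{a',a''\}$, and in that case the valuations differ by $2\nu(w_a)$. The extra term $2\ell_j\mu_j$ of $h_{a'j}$ has larger valuation than $\ell_{a'}\mu_j$. Hence $h_{ij}$ has the valuation of one of $\ell_i\mu_j$ and $\ell_j\mu_i$. So the list \eqref{eq:list} uses only one member of each exceptional couple, and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We keep the choices made in Section \ref{sec:constr}. The main step is the following.

\begin{proposition}\label{prop:system}
There is a system of linear forms $(f_0;f_1,\dots,f_{\kappa(M)})$ which is singular along $\Sigma$ and has a separated transversal form.
\end{proposition}

Note that $b$, the differences $z_i-t_a$ with $i\in I_a\setminus\{a'\}$, and the non-diagonal coordinates form a regular system of parameters at the generic point of $\Sigma$. By \eqref{eq:identity} we may replace $b$ by $\widehat P$ in this system.

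\begin{proof}[Proof of Proposition \textup{\ref{prop:system}} in case {\rm(L)}]
Take $f_0=\widehat F$ and $f_1=\widehat P$. By \eqref{eq:identity} the transversal form is $-C-\sum h_{ij}x_{ij}^2$. It is separated by Lemma \ref{lem:classes}.
\end{proof}

In cases (S) and (G) the forms $\pi_{ij}$ are hyperbolic, and more equations are needed. We begin with a lemma on forms without square terms.

A \emph{node} of height $i$, where $0\le i\le s$, is a set of integers $\fn=[2^ij,\,2^i(j+1))$ contained in $[0,2^s)$. We write $|\fn|=i$. A node of positive height has a left half $\fn^-$ and a right half $\fn^+$. For a nonempty $T\subset[0,2^s)$, let $\fn(T)$ be the smallest node containing $T$. The \emph{branching nodes} of a set $S$ are the nodes $\fn(\{u,u'\})$ with $u\ne u'$ in $S$. There are $\#S-1$ of them.

\begin{lemma}\label{lem:tree}
Let $S\subset[0,2^s)$ be nonempty. Suppose that elements $D(\fn)\in K^*$ are given for its branching nodes, with $\nu(D(\fn))>\nu(D(\fn'))$ whenever $\fn\subsetneq\fn'$. Then the restriction of the form
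\[
\sum_{u<u'\text{ in }S}D\bigl(\fn(\{u,u'\})\bigr)\,y_uy_{u'}
\]
to the hyperplane $\sum_{u\in S}y_u=0$ has a diagonalization whose coefficients have the valuations $\nu(D(\fn))$.
\end{lemma}

\begin{proof}
Let $Y_\fn=\sum_{u\in S\cap\fn}y_u$, and put $\eta_\fn=Y_{\fn^-}$ for each branching node. Descending from the largest node, we see that on the hyperplane every $Y_\fn$ is an integral combination of the $\eta_{\fn'}$ with $\fn'\supsetneq\fn$. In particular the $\eta_\fn$ are coordinates there. The form equals
\[
\sum_\fn D(\fn)\,Y_{\fn^-}Y_{\fn^+}=\sum_\fn D(\fn)\,\eta_\fn(Y_\fn-\eta_\fn).
\]
Extend $\nu$ to an algebraic closure of $K$ and substitute $\eta_\fn=\xi_\fn/\sqrt{D(\fn)}$. The form becomes $-\sum\xi_\fn^2$ plus mixed terms whose coefficients are integer multiples of $\sqrt{D(\fn)/D(\fn')}$ with $\fn\subsetneq\fn'$. These have positive valuation. So each principal minor of the Gram matrix in the coordinates $\eta$ has the valuation of the corresponding product of the $D(\fn)$. The ratios of consecutive leading principal minors give the required diagonalization over $K$.
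\end{proof}

\begin{construction}\label{con:colors}
The \emph{color} of an edge $\{u,v\}$ is $u\oplus v$. The graph of \ref{sit:charts} has exactly $\kappa(M)$ colors, and the edges of color $1$ are the diagonal ones. All edges $e$ of a color $\gamma$ have the same height $|\fn(e)|$, which we denote by $|\gamma|$. It is at least $2$ for $\gamma\ne1$. Choose
\begin{itemize}
\item squarefree monomials $\tau_1,\dots,\tau_s$;
\item a squarefree monomial $\omega(\fn)$ for each node;
\item for $2\le i<|\fn|$, a monomial $\delta(i,\fn)$ of degree $5d(2s-i-|\fn|)$ or one more.
\end{itemize}
For an integer $\gamma=\sum\gamma_j2^{j-1}$ with $\gamma_j\in\{0,1\}$, put $\tau^\gamma=\prod\tau_j^{\gamma_j}$. For an edge $e$, let $\tau_e$ be the product of the $\tau_j$ over the binary digits $j$ which equal $1$ at both ends of $e$. Put
\[
y_e=\tau_e\,\omega(\fn(e))\,x_e .
\]
We index the equations other than $f_0$ by the colors. Put $f_1=\widehat P$. For each color $\gamma\ne1$, use Lemma \ref{lem:interp}(iii) to choose a linear form
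\begin{equation}\label{eq:fgamma}
f_\gamma\equiv\sum_{e\text{ of color }\gamma}y_e\pmod{\cI^2}.
\end{equation}

Now consider a set $T=\{n_1<n_2<n_3<n_4\}\subset[0,2^s)$ with $n_1\oplus n_2\oplus n_3\oplus n_4=0$. Each half of $\fn(T)$ contains two elements of $T$. The nodes $\fn_1=\fn(\{n_1,n_2\})$ and $\fn_2=\fn(\{n_3,n_4\})$ have the same height $i(T)<|\fn(T)|$. If $i(T)\ge2$, then $T$ contains no pair $\{2i,2i+1\}$. Let $2\sigma_j$ be the number of elements of $T$ whose $j$th digit is $1$, and put $\tau_T=\prod\tau_j^{\sigma_j}$. By Lemma \ref{lem:interp}(iii) there is a linear form
\begin{equation}\label{eq:fzero}
f_0\equiv\widehat F+\sum_{T:\ i(T)\ge2}\delta\bigl(i(T),\fn(T)\bigr)\,\omega(\fn_1)\,\omega(\fn_2)\,\tau_T\Pf(T)\pmod{\cI^3}.
\end{equation}
\end{construction}

\begin{proof}[Proof of Proposition \textup{\ref{prop:system}} in cases {\rm(S)} and {\rm(G)}]
By \eqref{eq:identity} and \eqref{eq:fgamma}, the forms $f_\gamma$ are part of a regular system of parameters at the generic point of $\Sigma$, and $f_0-\widehat Rf_1\in\cI^2$. So our system is singular along $\Sigma$.

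Each term of $\pi_{ij}$, and each term of
\[
\Pf(T)=x_{n_1n_2}x_{n_3n_4}-x_{n_1n_3}x_{n_2n_4}+x_{n_1n_4}x_{n_2n_3},
\]
is a product over two edges of the same color $\gamma\ne1$. Hence the transversal form is the orthogonal sum of $-C$ and of forms $q_\gamma$, $\gamma\ne1$. Here $q_\gamma$ is a form without square terms in the variables $y_e$ of color $\gamma$, restricted to the hyperplane $\sum y_e=0$.

\smallskip
\emph{The coefficients of $q_\gamma$.} Let $e\ne e'$ be edges of color $\gamma$ with left ends $u,u'$. Put $T=e\cup e'$ and $\fn=\fn(\{u,u'\})$. Comparing binary digits one at a time gives $\tau_T=\tau^\gamma\tau_e\tau_{e'}$, so that
\[
\tau_T\,x_ex_{e'}=\frac{\tau^\gamma\,y_ey_{e'}}{\omega(\fn(e))\,\omega(\fn(e'))}.
\]
The coefficient of $y_ey_{e'}$ is read off from \eqref{eq:identity} and \eqref{eq:fzero}. There are three cases.

a) $\fn(e)\ne\fn(e')$. Then $\fn=\fn(T)$, $|\fn|>|\gamma|=i(T)$, and the coefficient is
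\[
\tau^\gamma\,\delta(|\gamma|,\fn).
\]

b) $\fn(e)=\fn(e')$ and $|\fn|\ge2$. Then $\fn(T)$ is the node $\hat\fn$ of height $|\gamma|>|\fn|$ containing $\fn$. We have $\fn_1=\fn$ and $\fn_2=\fn\oplus\gamma$, and the coefficient is
\[
\pm\,\tau^\gamma\,\delta(|\fn|,\hat\fn)\,\frac{\omega(\fn)\,\omega(\fn\oplus\gamma)}{\omega(\hat\fn)^2}.
\]
The sign is minus exactly when adding $\gamma$ preserves the order of $u$ and $u'$, that is, when the digit $\gamma_{|\fn|}$ is $0$.

c) $|\fn|=1$. Write $\fn=\{2i,2i+1\}$ and $\fn\oplus\gamma=\{2j,2j+1\}$. The pair $\{e,e'\}$ is determined by $\gamma$ and $\fn$, and the coefficient is
\[
\pm\frac{h_{ij}}{\tau_e\tau_{e'}\,\omega(\fn(e))^2}.
\]
Its class is $[h_{ij}]$ for odd $\gamma$, and $[h_{ij}]+[\tau_1]$ for even $\gamma$.

In each case the coefficient depends only on $\gamma$ and $\fn$. Denote it by $D_\gamma(\fn)$.

\smallskip
\emph{Their orders.} In cases a) and b), the order of $D_\gamma(\fn)/\tau^\gamma$ is
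\[
5d\,(2s-|\gamma|-|\fn|)+\theta,\qquad-2d\le\theta\le2d+1 .
\]
So for fixed $\gamma$ the order of $D_\gamma(\fn)$ increases strictly as $|\fn|$ decreases, and it is at most $13sd$. In case c) the order is at least $2pL-2(s+1)d>13sd$. Thus Lemma \ref{lem:tree} applies to the set of left ends of the edges of color $\gamma$. It shows that $q_\gamma$ has a diagonalization with classes $[D_\gamma(\fn)]$.

\smallskip
\emph{Their classes.} Choose the classes of all $\tau_j$, $\omega(\fn)$ and $\delta(i,\fn)$ independently and uniformly in $\FF_2^d$. In cases a) and b), the class $[D_\gamma(\fn)]$ is a sum of these variables which involves some $\delta$ and determines the pair $(\gamma,\fn)$. The classes in case c), and those of the coefficients of $C$, are constants or constants plus $[\tau_1]$. They are pairwise distinct as expressions, by Lemma \ref{lem:classes}.

We thus have at most $N$ distinct expressions, and any two take the same value with probability at most $2^{-d}$. Since $N^2<2^d$, some choice makes all the values distinct. For this choice the transversal form is separated.
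\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:main}}]
If $c$ is at least the index of $M$, then $K_X$ is effective. So $X$ is not uniruled, and Lemma \ref{lem:bundle} applies.

Suppose that $c$ is less than the index. For large $N$ the number $N-r$ of non-diagonal coordinates is at least $c+1$. Take the system of Proposition \ref{prop:system}, with transversal form $q$. Adjoin to it $c-1-\kappa(M)$ non-diagonal coordinates, keeping the differentials of the equations other than $f_0$ independent. We get a system of $c$ linear forms singular along $\Sigma$, whose transversal form is a subform $q'$ of $q$ in at least two variables.

Since $N^3<2^d$, Lemma \ref{lem:separated} gives a squarefree monomial $g$ such that $q'\perp\langle-g\rangle$ is anisotropic with first Witt index $1$. This monomial is multi-affine in $z$, so it is the restriction to $\Sigma$ of the linear form $\widehat g$. As $\Sigma$ is not uniruled, Proposition \ref{prop:criterion} completes the proof.
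\end{proof}

\section{Concluding remarks}\label{sec:rem}

\subsection{Small rank}
The constant $N_0$ is effective, but large. Some restriction on the rank is necessary: the Mukai fourfolds of genus $9$ have $c=2>\kappa(M)$ and are rational (\cite[\S6.2]{PZ2}). We do not know the least $k$ for which a very general section of $\LG(k,2k)$ of codimension $2$ is not ruled. Our method also says nothing about which Mukai fourfolds of genus at most $6$ are cylindrical.

\subsection{Rationality questions}
The range $\kappa_0(M)<c\le\kappa(M)$ is not covered here. Small examples suggest that $\kappa(M)$ is the more relevant bound. We have $\kappa(\OG^+(5,10))=7$ and $\kappa(\Gr(2,6))=4$, and these are exactly the largest codimensions of rational Mukai varieties of genus $7$ and $8$. For odd $l$ we have $2\circ l=l+1$, which is the codimension of the rational sections of $\Gr(2,l+2)$ found in \cite{BCV}. Are there, in large rank, very general sections in this range which are not ruled?

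\subsection{Cylindricity in the borderline codimension}
In cases (i) and (ii) of Theorem \ref{thm:sharp}, cylindricity of a very general section is decided in every codimension except $c=\kappa(M)$. Do the rational sections of this codimension contain cylinders?

\end{document}
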